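# The pro-ℓ Grothendieck–Teichmüller group is a Galois group for ℓ = 2, 3, 5, 7

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $\ell=2,3,5,7$ we prove that the absolute Galois group of $\mathbb Q$ surjects onto Drinfeld's pro-$\ell$ Grothendieck–Teichmüller group $GT_\ell$. This identifies $GT_\ell$ with the Galois group over $\mathbb Q$ of the maximal pro-$\ell$ extension of $\mathbb Q(\zeta_\ell)$ unramified outside $\ell$ and $\infty$. For the same primes, the Galois Lie algebra equals the stable derivation algebra over $\mathbb Z_\ell$ in every weight.

## 1. Introduction

Let $F$ be the pro-$\ell$ fundamental group of $\mathbb P^1_{\overline{\mathbb Q}}\setminus\{0,1,\infty\}$. The Galois action gives a homomorphism
$$\rho_\ell:G_{\mathbb Q}\longrightarrow GT_\ell\subset\operatorname{Aut}(F),$$
where $GT_\ell$ is defined by three explicit equations. The basic question of Grothendieck–Teichmüller theory is whether these equations characterize the Galois elements [Dr, Ih2].

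The linearized, rational form of the question is the conjecture of Deligne and Ihara, on which Furusho based his comparison of multiple zeta values with the Galois action [Fu1, Conjecture 2.4.1]. It says that over $\mathbb Q_\ell$ the Galois Lie algebra equals the stable derivation algebra $\mathfrak{grt}_1$, and that both are free on one generator in each weight $3,5,7,\dots$.

Put $N=\ell$ for odd $\ell$, and $N=4$ for $\ell=2$. Let $\Omega_\ell$ be the maximal pro-$\ell$ extension of $\mathbb Q(\zeta_N)$ unramified outside $\ell$.

### Previous results

- The map $\rho_\ell$ factors through $\operatorname{Gal}(\Omega_\ell/\mathbb Q)$ (Ihara [Ih1]).
- The Galois Lie algebra over $\mathbb Q_\ell$ is free on the expected generators (Hain–Matsumoto [HM], Brown [Br]). By Sharifi [Sh, Theorem 1], it follows that for odd regular $\ell$ it is free over $\mathbb Z_\ell$, and that $\rho_\ell$ is injective on $\operatorname{Gal}(\Omega_\ell/\mathbb Q)$.
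- In 2026 OpenAI [OAI] proved the matching upper bound for $\mathfrak{grt}_1$. Shorter proofs were given by Willwacher [Wi] and Enriquez–Schneps [ES]. Willwacher also found explicit free generators modulo $2$. See also Markarian [Ma], who uses free pro-$2$ groups in this context.
- Galois surjectivity is known for some special quotients of the Grothendieck–Teichmüller group, such as those attached to dihedral $2$-groups [BDHP].

Thus the rational conjecture is now a theorem. It implies that the Galois image has finite index in every weight truncation of $GT_\ell$, but it does not bound these indices. To my knowledge, $\rho_\ell$ was not known to be surjective for any prime.

### Results

**Theorem A.** *Let $\ell\in\{2,3,5,7\}$. Then $\rho_\ell$ is surjective and induces an isomorphism*
$$\operatorname{Gal}(\Omega_\ell/\mathbb Q)\xrightarrow{\ \sim\ }GT_\ell .$$
*The subgroup of $GT_\ell$ on which the cyclotomic character is $1$ modulo $N$ is free pro-$\ell$, of rank $2,2,3,4$ respectively. The group $GT_2$ is the free pro-$2$ product $\mathbb Z/2*\mathbb Z_2$.*

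Let $D=\bigoplus_nD_n$ be the lattice of elements of $\mathfrak{grt}_1(\mathbb Q_\ell)$ with coefficients in $\mathbb Z_\ell$.

**Theorem B.** *For the same primes and every $n$, each element of $D_n$ is the weight-$n$ leading term of a Galois element. The Lie algebra $D$ is free over $\mathbb Z_\ell$ on one generator in each odd weight $\ge3$.*

**Corollary C.** *The action of $G_{\mathbb Q}$ on the compositum $\Omega_2\Omega_3\Omega_5\Omega_7$ extends to the profinite group $\widehat{GT}$. If a dessin d'enfant has nilpotent monodromy group of order $2^a3^b5^c7^d$, then its $\widehat{GT}$-orbit equals its Galois orbit.*

We do not settle the primes $\ell\ge11$, or the profinite conjecture $G_{\mathbb Q}=\widehat{GT}$.

### Method

We take leading terms in the group algebra $\mathbb F_\ell[[F]]$. There a Galois element with cyclotomic character $1+N$ also has a leading derivation of positive weight. We show that this derivation and finitely many Soulé derivations generate a free Lie algebra over $\mathbb F_\ell$. To do so we find a subquotient of the free algebra on which all of them, or all but one, are inner to leading order. Freeness modulo $\ell$ makes the Galois lattice saturated, and the rational upper bound then forces it to be all of $D$.

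For $\ell=2$ the subquotient and the freeness statement come from [OAI, Wi]. The recursion in §4 is a variant of one in [Sh]. Proving freeness by degeneration in characteristic $\ell$ goes back to Deligne [De]. Solutions of the $\mathfrak{grt}_1$ equations modulo $\ell$ in weight $\ell-1$ were found for $\ell=3,5$ by Podkopaeva [Po].

## 2. Definitions and quoted results

The group $F$ is free pro-$\ell$ on $X,Y$. Put $Z=(XY)^{-1}$. The group $GT_\ell$ consists of the pairs $(\lambda,f)\in\mathbb Z_\ell^\times\times[F,F]$ such that, with $\nu=(\lambda-1)/2$,
$$f(X,Y)f(Y,X)=1,\tag{I}$$
$$f(Z,X)Z^\nu f(Y,Z)Y^\nu f(X,Y)X^\nu=1,\tag{II}$$
$$f(x_{12},x_{23}x_{24})f(x_{13}x_{23},x_{34})=f(x_{23},x_{34})f(x_{12}x_{13},x_{24}x_{34})f(x_{12},x_{23}).\tag{III}$$
The last equation is in the pro-$\ell$ pure braid group on four strands. We identify $(\lambda,f)$ with the automorphism $X\mapsto X^\lambda$, $Y\mapsto f^{-1}Y^\lambda f$. This makes $GT_\ell$ a closed subgroup of $\operatorname{Aut}(F)$ [Dr].

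Let $\Gamma_nF$ be the lower central series. For $n\ge2$ put
$$U^n=\{(1,f)\in GT_\ell: f\in\Gamma_nF\}.$$
This is the kernel of the action on $F/\Gamma_{n+1}F$. So $U^n$ is normal, $[U^i,U^j]\subset U^{i+j}$, and $\bigcap U^n=1$.

The *leading term* of $(1,f)\in U^n$ is the class of $f$ in $\Gamma_nF/\Gamma_{n+1}F=\operatorname{Lie}_{\mathbb Z_\ell}(x,y)_n$. It satisfies the linearizations of (I)–(III), which define $\mathfrak{grt}_1$ [Dr]. We obtain injections
$$U^n/U^{n+1}\hookrightarrow D_n=\mathfrak{grt}_1(\mathbb Q_\ell)\cap\operatorname{Lie}_{\mathbb Z_\ell}(x,y)_n .$$
Group commutators correspond to brackets of the derivations $x\mapsto0$, $y\mapsto[y,\psi]$. We have $D_2=0$, and $D_3$ is spanned by $[x+y,[x,y]]$.

We use four external results.

**(Q1)** [Dr, Ih1, Ih3] The Galois action at the tangential base point $\overrightarrow{01}$ lands in $GT_\ell$ and factors through $\operatorname{Gal}(\Omega_\ell/\mathbb Q)$. The component $\lambda$ is the cyclotomic character, and complex conjugation maps to $(-1,1)$.

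**(Q2)** [OAI; Wi, Theorem 1.1; ES] The rank of $D_n$ is at most $d_n$, the dimension in weight $n$ of the free Lie algebra on one generator in each weight $3,5,7,\dots$.

**(Q3)** [Sh, §2] Let $\ell$ be an odd regular prime, and let $m$ be odd with $3\le m\le\ell$. There is a Galois element of $U^m$ whose leading term has unit coefficient at $(\operatorname{ad}x)^{m-1}y$.

Indeed, Sharifi constructs a Galois element of $U^m$ whose value under the $m$-th Soulé character generates the image of that character. The image is $\mathbb Z_\ell$ by [IS]. On $U^m$ the character is $(\ell^{m-1}-1)(m-1)!$ times the stated coefficient, up to sign [Ih4].

**(Q4)** [Fu2] For $\psi\in\mathfrak{grt}_1$ in characteristic zero, the functional
$$(k_1,\dots,k_r)\longmapsto(-1)^r\cdot\big(\text{coefficient of }x^{k_1-1}y\cdots x^{k_r-1}y\text{ in }\psi\big)$$
vanishes on stuffle products of nonempty indices with $k_1\ge2$. We use this once, for $\ell=7$.

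We call a family of elements *free* if it freely generates the subalgebra, Lie or associative, that it generates. An associatively free family is Lie free. We use three standard facts.

**(F1)** In a graded algebra, a family is free if its lowest-degree components form a free family.

**(F2)** Homogeneous elements of a free associative algebra form a free family if no member's lexicographically largest word is a prefix of another's.

**(F3)** (Lazard elimination.) In the free Lie algebra on $t_0,\dots,t_r$, the ideal generated by $t_1,\dots,t_r$ is freely generated by the $(\operatorname{ad}t_0)^jt_i$ with $j\ge0$ and $i\ge1$.

We also use that the centralizer of a generator $t$ of a free associative algebra consists of the polynomials in $t$.

## 3. Galois elements modulo ℓ

In §§3–4, $\ell$ is $2$ or any odd regular prime. Put
$$h=[\mathbb Q(\zeta_N):\mathbb Q],\qquad M=\{3,5,\dots,h+1\}.$$
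Thus $h=2$ for $\ell=2$, and $h=\ell-1$ otherwise.

### Symbols

Identify $\mathbb F_\ell[[F]]$ with $\mathbb F_\ell\langle\!\langle x,y\rangle\!\rangle$ by $X=1+x$, $Y=1+y$. Let $\mathfrak m$ be its augmentation ideal and $V=\mathbb F_\ell\langle x,y\rangle$ its associated graded algebra. Put $z=-x-y$.

An element $g\in GT_\ell$ has *level* $\ge n$, where $n\ge1$, if $g-1$ maps $x$ and $y$ into $\mathfrak m^{n+1}$. Then $g-1$ induces a derivation of $V$ of degree $n$, the *symbol* of $g$ at level $n$. The following rules are immediate.

- Symbols at a fixed level add under composition.
- A commutator of elements of levels $\ge i$ and $\ge j$ has level $\ge i+j$. Its symbol is the bracket of the two symbols.
- If $g$ has level $\ge n$, then $g^\ell$ has level $\ge\ell n$, since $g^\ell-1=(g-1)^\ell$.
- Conjugation by $(\lambda,f)$ multiplies a symbol at level $n$ by $\lambda^n$.

An element of $U^n$ with leading term $\psi$ has level $\ge n$. Its symbol is $x\mapsto0$, $y\mapsto[y,\psi]$ modulo $\ell$. This symbol vanishes only if $\psi\equiv0\pmod\ell$, because a Lie polynomial of degree $n\ge2$ has no $y^n$ term.

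**Proposition 3.1.** *The Galois image contains an element $\gamma$ of level $\ge h$ with $\lambda(\gamma)=1+N$, and elements $s_m\in U^m$ for $m\in M$, with the following properties. Their symbols $\delta_n$, for $n\in\{h\}\cup M$, have the form*
$$\delta_nx=\kappa_nx^\ell,\qquad\delta_ny=\kappa_ny^\ell+[y,\psi_n],$$
*where $\psi_n\in V$ is a Lie polynomial of degree $n$.*

(a) *If $\ell=2$, then $\kappa_2=\kappa_3=0$, $\psi_2=[x,y]$ and $\psi_3=[x+y,[x,y]]$.*

(b) *If $\ell$ is odd, then $\kappa_h=1$ and $\kappa_m=0$ for $m\in M$. The leading term of $s_m$ has coefficient $1/2$ at $(\operatorname{ad}x)^{m-1}y$. For each $n$,*
$$\kappa_n(x^\ell+y^\ell+z^\ell)+[\psi_n(x,y),x]+[\psi_n(z,y),z]=0.\tag{1}$$
*The leading term of $s_m$ satisfies* (1) *with $\kappa=0$ already over $\mathbb Z_\ell$.*

*Proof.* (a) Choose a Galois element $\gamma=(5,f)$. The degree-two part of (II) shows that the class of $f$ in $\Gamma_2F/\Gamma_3F$ is $\frac{\lambda^2-1}{24}[x,y]=[x,y]$. Since $X^4=1+x^4$ and $Y^4=1+y^4$, the symbol of $\gamma$ is as stated.

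Complex conjugation has symbol $\delta_1:x\mapsto x^2,\ y\mapsto y^2$ at level $1$. Let $s_3$ be its commutator with $\gamma$. Then $s_3\in U^2=U^3$. Its symbol $[\delta_1,\delta_2]$ kills $x$ and sends $y$ to
$$[y,\delta_1[x,y]]=[y,[x^2,y]+[x,y^2]]=[y,\psi_3].$$

(b) The $s_m$ come from (Q3), after raising to suitable powers in $\mathbb Z_\ell^\times$.

Choose a Galois element $t$ such that $\lambda(t)$ topologically generates $\mathbb Z_\ell^\times$. In the closed subgroup generated by $t$, choose $\gamma=(1+\ell,f)$. It has level $\ge1$ and commutes with $t$. By the conjugation rule, its exact level is divisible by $\ell-1$, so it is at least $h$.

Suppose the lowest homogeneous part of $f-1$ had degree $j<h$. It would commute with $y$, and so be a nonzero multiple of $y^j$. This is impossible, since $f\in[F,F]$. Hence $f\equiv1+\psi_h\pmod{\mathfrak m^{h+1}}$. The form $\psi_h$ is primitive of degree less than $\ell$, so it is a Lie polynomial. The formula for $\delta_h$ now follows from $X^\ell=1+x^\ell$ and $Y^\ell=1+y^\ell$.

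To prove (1), apply (II) to the triple $(X,X^{-1}Y^{-1},Y)$. Since $X^{-1}Y^{-1}=X^{-1}ZX=YZY^{-1}$, this gives
$$f(Y,X)Y^{\nu+1}f(Z,Y)Z^{\nu+1}f(X,Z)X^{\nu+1}=1.$$
Solve (II) for $f(X,Y)X^\nu$, solve this equation for $X^{\nu+1}f(Y,X)$, and multiply. Using (I), we obtain
$$f(X,Y)X^\lambda f(X,Y)^{-1}\cdot Y^{\nu+1}\cdot f(Z,Y)Z^\lambda f(Z,Y)^{-1}\cdot Y^\nu=1 .$$
Compare this with $XYZ=1$ in degree $n+1$. For $\gamma$ we have $Y^\nu=1+\frac12y^\ell+\cdots$, and the comparison gives (1). For $s_m$ we have $\nu=0$, and the comparison can be made over $\mathbb Z_\ell$. ∎

The main step of the paper is the following theorem, proved in §§5–6.

**Theorem D.** *For $\ell\in\{2,3,5,7\}$, the derivations $\delta_n$, $n\in\{h\}\cup M$, freely generate a Lie algebra over $\mathbb F_\ell$.*

## 4. Freeness implies surjectivity

Assume the conclusion of Theorem D for $\ell$. We deduce Theorems A and B.

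Let $H$ be the closed subgroup generated by $\gamma$ and the $s_m$, $m\in M$. Define $\delta_m$ for all odd $m\ge3$ by the recursion $\delta_{m+h}=[\delta_h,\delta_m]$. By (F3), the family $\delta_3,\delta_5,\delta_7,\dots$ is Lie free.

**Proposition 4.1.** *For every $n\ge2$:*

(a) *if $n$ is odd, there is an element $s_n\in H\cap U^n$ with symbol $\delta_n$;*

(b) *the leading term map $H\cap U^n\to D_n$ is surjective.*

*Proof.* We use induction on $n$. The case $n=2$ is trivial.

(a) We may assume $n>h+1$, so $n-h\ge3$. The commutator $g$ of $\gamma$ and $s_{n-h}$ lies in $H\cap U^{n-h}$. It has level $\ge n$ and symbol $\delta_n$. We move it into $U^n$ without changing its symbol.

Suppose $g\in U^j$ with $n-h\le j<n$. Its symbol at level $j$ vanishes, so its leading term is $\ell\psi$ for an integral Lie polynomial $\psi$. By the definition of $D_j$, we have $\psi\in D_j$. By (b) for $j$, some $g'\in H\cap U^j$ has leading term $\psi$. Then $g(g')^{-\ell}\in H\cap U^{j+1}$.

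The element $(g')^\ell$ has level at least
$$\ell j\ge(n-h)+3(\ell-1)>n .$$
So $g(g')^{-\ell}$ still has level $\ge n$ and symbol $\delta_n$. After $h$ such steps we obtain $s_n$.

(b) Take a basis of Lie monomials for the weight-$n$ part of the free Lie algebra on generators of weights $3,5,7,\dots$. The corresponding iterated commutators of the $s_m$ are $d_n$ elements of $H\cap U^n$. Their symbols are linearly independent, so their leading terms are independent modulo $\ell$.

These leading terms therefore span a direct summand of $\operatorname{Lie}_{\mathbb Z_\ell}(x,y)_n$ of rank $d_n$. This summand lies in $D_n$, which has rank at most $d_n$ by (Q2). Hence it equals $D_n$. ∎

**Proof of Theorem B.** The first assertion is Proposition 4.1(b). Its proof shows that a basis of the free Lie algebra maps to a $\mathbb Z_\ell$-basis of $D$. ∎

**Proof of Theorem A.** *Surjectivity.* Proposition 4.1 gives $U^n=(H\cap U^n)U^{n+1}$ for all $n\geq 2$. Since $H$ is closed, it contains $U^2=\ker\lambda$. Also $\lambda(H)=1+N\mathbb Z_\ell$. Thus
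$$H=\{g\in GT_\ell:\lambda(g)\equiv1\bmod N\}.$$
The Galois image contains $H$, and the cyclotomic character is surjective. Hence $\rho_\ell$ is surjective.

*Freeness of $H$.* Put $r=1+h/2\ge2$. Let $P$ be the free pro-$\ell$ group of rank $r$, mapping onto $H$ through the chosen generators. Write $\mathbb F_\ell[[P]]=\mathbb F_\ell\langle\!\langle T_n\rangle\!\rangle$, where $n\in\{h\}\cup M$ and $T_n$ has weight $n$.

Suppose $g\ne1$ lies in the kernel of $P\to H$. The lowest-weight part $W$ of $g-1$ vanishes when evaluated at the operators $\delta_n$. It is primitive, hence a restricted Lie polynomial. Choose $T_n$ not commuting with $W$. Then $[T_n,W]$ is a nonzero ordinary Lie polynomial vanishing at the $\delta$'s. This contradicts Theorem D. So $H$ is free of rank $r$.

*Injectivity.* Let $K=\mathbb Q(\zeta_N)$, whose class number is prime to $\ell$. By Kummer theory, the minimal number of generators of $\operatorname{Gal}(\Omega_\ell/K)$ is
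$$\dim_{\mathbb F_\ell}\big(\mathcal O_K[1/\ell]^\times\otimes\mathbb F_\ell\big)=1+h/2=r.$$
A surjection from an $r$-generated pro-$\ell$ group onto a free pro-$\ell$ group of rank $r$ is an isomorphism. Hence $\operatorname{Gal}(\Omega_\ell/K)\cong H$, and so $\operatorname{Gal}(\Omega_\ell/\mathbb Q)\cong GT_\ell$.

Finally let $\ell=2$. Complex conjugation and $\gamma$ give a surjection $\mathbb Z/2*\mathbb Z_2\to GT_2$. The preimage of $H$ is generated by $\gamma$ and one conjugate of $\gamma$, so it maps isomorphically onto $H$. Hence the surjection is an isomorphism. ∎

**Proof of Corollary C.** Each $\Omega_\ell$ meets the compositum of the other three in a field unramified at all finite primes, hence in $\mathbb Q$. So
$$\operatorname{Gal}(\Omega_2\Omega_3\Omega_5\Omega_7/\mathbb Q)=\prod_{\ell\le7}GT_\ell .$$
The natural map from $\widehat{GT}$ to this product gives the required action. The action of $\widehat{GT}$ on the dessins in question factors through the product, and $G_{\mathbb Q}$ surjects onto it. ∎

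## 5. Theorem D for ℓ = 2 and ℓ = 3

Let $\xi,\eta$ be a basis of the degree-one part of $V$. Put $\partial=\operatorname{ad}\xi$ and $e_i=\partial^i\eta$. Let $A$ be the subalgebra generated by $\xi^\ell,e_0,\dots,e_{\ell-1}$.

**Lemma 5.1.** *The algebra $A$ is free on these generators. It is stable under $\partial$ and contains every homogeneous Lie polynomial of degree $\ge2$. A derivation $d$ of $V$ with $d\xi,d\eta\in A$ preserves $A$, and*
$$d(\xi^\ell)=\partial^{\ell-1}(d\xi),\qquad de_i=\partial^i(d\eta)+\sum_{j<i}\binom ij[\partial^{i-j-1}(d\xi),e_j].\tag{2}$$

*Proof.* For the order $\xi>\eta$, the leading words of the generators are $\xi^\ell$ and $\xi^i\eta$ with $i<\ell$. So (F2) applies. Since $\partial^\ell=\operatorname{ad}\xi^\ell$, all $e_i$ lie in $A$. This gives stability under $\partial$ and, by (F3), the statement on Lie polynomials.

The first formula in (2) follows from $\binom{\ell-1}j\equiv(-1)^j$. The second follows by induction from $de_{i+1}=[d\xi,e_i]+\partial(de_i)$. ∎

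In this section take $\xi=x$ and $\eta=y$. The derivations $\delta_2,\delta_3$ preserve $A$ and kill $x^\ell$.

**The prime 2** (cf. [Wi, §4]). Pass to $A/(x^2)=\mathbb F_2\langle e_0,e_1\rangle$, where $e_i=0$ for $i\ge2$. We have $\psi_2=e_1$ and $\psi_3=e_2+[e_0,e_1]$. Both $\partial\psi_2$ and $\partial\psi_3$ vanish in the quotient. Since
$$\delta_ne_0=[e_0,\psi_n],\qquad\delta_ne_1=[e_1,\psi_n]+[e_0,\partial\psi_n],$$
the induced derivations are $\operatorname{ad}e_1$ and $\operatorname{ad}[e_0,e_1]$.

The pair $e_1,[e_0,e_1]$ is free by (F2). Moreover $\operatorname{ad}$ is injective on the augmentation ideal of a free algebra of rank $\ge2$. So $\delta_2,\delta_3$ are Lie free.

**The prime 3.** Since $x^3+y^3+z^3=-[x-y,[x,y]]$, equation (1) gives $\psi_2=e_1$. After rescaling $\delta_3$, we have $\psi_3=e_2+[e_0,e_1]$. As $\partial(y^3)=[e_0,[e_0,e_1]]$, this means
$$\delta_2y=[e_0,e_1]+y^3,\qquad\delta_3y=[e_0,e_2]+\partial(y^3).$$
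Both derivations preserve the ideal $(x^3,e_0)$ of $A$, and the quotient is $\mathbb F_3\langle e_1,e_2\rangle$.

Every $\partial^j(y^3)$ vanishes in the quotient. For $j\le2$ each of its terms contains $e_0$, and for $j\ge3$ we use $\partial^3=\operatorname{ad}x^3$. Formula (2) now gives
$$\delta_2e_1=0,\qquad\delta_2e_2=[e_1,e_2],\qquad\delta_3e_1=[e_1,e_2],\qquad\delta_3e_2=0.$$
So the induced derivations are $\operatorname{ad}e_1$ and $-\operatorname{ad}e_2$, which are Lie free. ∎

## 6. Theorem D for ℓ = 5 and ℓ = 7

### 6.1. Symmetric coordinates

Now take $\eta=y/2$ and $\xi=x+y/2$. Then $x=\xi-\eta$ and $z=-\xi-\eta$. The involution $\tau:\xi\mapsto-\xi,\ \eta\mapsto\eta$ exchanges $x$ and $z$. Write $\psi=\psi_++\psi_-$ for the decomposition into $\tau$-even and $\tau$-odd parts.

The *depth* is the degree in $\eta$, and $O(d)$ denotes terms of depth $\ge d$. We abbreviate
$$\langle ij\rangle=[e_i,e_j],\qquad\langle ijk\rangle=[e_i,[e_j,e_k]],$$
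and similarly for four indices.

Let $S_i$ be the depth-$i$ part of $(\xi+\eta)^\ell$, that is, the sum of all words of length $\ell$ and depth $i$. By Jacobson's formula, $S_i$ is a Lie polynomial for $0<i<\ell$, and $S_1=e_{\ell-1}$. Put
$$\omega=\langle03\rangle-\langle12\rangle\quad(\ell=5),\qquad\omega=\langle05\rangle-\langle14\rangle+\langle23\rangle\quad(\ell=7).$$
Then $\partial\omega=[\eta,e_{\ell-1}]$, already over $\mathbb Z$. The identity $[\xi+\eta,(\xi+\eta)^\ell]=0$ gives $\partial S_{i+1}=-[\eta,S_i]$. Since $\partial$ is injective in positive depth,
$$S_2=-\omega,\qquad\partial S_3=[\eta,\omega].\tag{3}$$

Fix $n\in\{h\}\cup M$, and write $\psi=\psi_n$, $\kappa=\kappa_n$. Equation (1) becomes
$$\partial\psi_--[\eta,\psi_+]=-\kappa(S_1+S_3+\dots+S_{\ell-2}).\tag{4}$$
Put $\Delta=\delta_n+\operatorname{ad}\psi$. By (1),
$$\Delta x=\kappa x^\ell+[\psi,x],\qquad\Delta y=\kappa y^\ell,\qquad\Delta z=\kappa z^\ell+[\tau\psi,z].$$
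Hence $\Delta$ commutes with $\tau$, and
$$\Delta\eta=\kappa\eta^\ell,\qquad\Delta\xi=\tfrac\kappa2(x^\ell-z^\ell)+\beta,\qquad\text{where }\beta=-\partial\psi_++[\eta,\psi_-].\tag{5}$$

### 6.2. Terms of low depth

By Proposition 3.1, $\psi_m=e_{m-1}+O(2)$ for $m\in M$. We need more terms in weights $\ell-1$ and $\ell$.

**Lemma 6.1.** *For $\ell=5$,*
$$S_3=\langle002\rangle+2\langle101\rangle,$$
$$\psi_4=-e_3-\langle02\rangle+O(3),\qquad\psi_5=e_4+\omega+3S_3+O(4).$$
*For $\ell=7$,*
$$S_3=\langle004\rangle+5\langle013\rangle-\langle103\rangle-3\langle202\rangle+3\langle112\rangle,$$
$$\psi_6=-e_5-\langle04\rangle-3\langle13\rangle+O(3),\qquad\psi_7=e_6+\omega-S_3+O(4).$$

*Proof.* Let $L_{i,j}$ be the space of Lie polynomials of bidegree $(i,j)$ in $(\xi,\eta)$. Over any field, the map
$$L_{i,j}\oplus L_{i-1,j+1}\to L_{i,j+1},\qquad(\varphi,\chi)\mapsto\partial\chi-[\eta,\varphi]\tag{6}$$
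is surjective. By Witt's formula the dimensions are:

| $(i,j)$ | $(2,2)$ | $(4,2)$ | $(2,3)$ | $(4,3)$ |
|---|---|---|---|---|
| source | $1+1$ | $2+3$ | $2+1$ | $5+5$ |
| target | $2$ | $5$ | $2$ | $8$ |

Call $\varphi\in L_{\ell-3,3}$ *special* if $[\eta,\varphi]\in\partial L_{\ell-4,4}$. The special elements form a space of dimension $1$ for $\ell=5$, and of dimension $2$ for $\ell=7$. For $\ell=7$ a basis, over $\mathbb Q_7$ or $\mathbb F_7$, is
$$P_1=\langle004\rangle+2\langle013\rangle+2\langle103\rangle+2\langle112\rangle,$$
$$P_2=3\langle013\rangle-3\langle103\rangle-3\langle202\rangle+\langle112\rangle.$$
Indeed, the Jacobi identity gives
$$[\eta,P_1]=\partial\big(\langle0003\rangle+\langle0012\rangle+\langle0102\rangle-\langle1002\rangle\big),$$
$$[\eta,P_2]=\partial\big(3\langle0012\rangle-3\langle0102\rangle+\langle1101\rangle\big).$$
We record three coefficients of each:

| word | $\xi^4\eta^3$ | $\xi^2\eta\xi^2\eta^2$ | $\xi^2\eta^2\xi^2\eta$ |
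|---|---|---|---|
| $P_1$ | $1$ | $0$ | $-2$ |
| $P_2$ | $0$ | $-6$ | $-4$ |

*The element $S_3$.* It is special, and all its coefficients are $1$. For $\ell=7$ the table gives $S_3=P_1+P_2$, which is the stated formula. For $\ell=5$, write $S_3$ in the basis $\langle002\rangle,\langle101\rangle$ of $L_{2,3}$ and compare the coefficients of $\xi^2\eta^3$ and $\xi\eta\xi\eta^2$.

*Weight $\ell-1$.* The depth-one part of (4) gives $\psi_{\ell-1}=-e_{\ell-2}+O(2)$. The depth-two and depth-three parts $\varphi,\chi$ of $\psi_{\ell-1}$ satisfy $\partial\chi-[\eta,\varphi]=-S_3$. Here (6) is bijective, so the solution is unique. Substitution shows that it is
$$\varphi=-\langle02\rangle,\qquad\chi=-2\langle001\rangle\qquad(\ell=5),$$
$$\varphi=-\langle04\rangle-3\langle13\rangle,\qquad\chi=-2\langle003\rangle+\langle012\rangle+3\langle102\rangle\qquad(\ell=7).$$

*Weight $\ell$.* Let $\Psi\in D_\ell$ be the leading term of $s_\ell$. It satisfies (4) with $\kappa=0$ over $\mathbb Z_\ell$. Hence
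$$\Psi=e_{\ell-1}+\omega+\Psi^{(3)}+O(4),$$
where $\Psi^{(3)}$ is special.

Modulo the second derived algebra, write $\Psi\equiv Q(s,t)e_1$, where $s=\operatorname{ad}\xi$ and $t=\operatorname{ad}\eta$ commute. Equation (4) says that $Q=(s+t)R$ with $R$ even in $s$. The relation $\Psi(y,x)=-\Psi(x,y)$, which comes from (I), makes $R$ invariant under $x\leftrightarrow y$.

So $R$ is invariant under all permutations of $x,y,z$. The ring of such invariants is generated by $s^2+3t^2$ and a cubic. Since $R$ has degree $2$ or $4$, we get $R=(s^2+3t^2)^{(\ell-3)/2}$. Therefore the coefficient of $\langle002\rangle$ in $\Psi^{(3)}$ is $3$ for $\ell=5$, and that of $\langle004\rangle$ is $6$ for $\ell=7$.

For $\ell=5$ this gives $\Psi^{(3)}\equiv3S_3\pmod5$. For $\ell=7$ it gives $\Psi^{(3)}=6P_1+qP_2$, and it remains to find $q$.

Write $\Psi$ in the letters $x,\eta$, and let $c(k_1,\dots,k_r)$ be the coefficient of $x^{k_1-1}\eta\cdots x^{k_r-1}\eta$. Apply (Q4) to
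$$(3)*(3,1)=2(3,3,1)+(3,1,3)+(6,1)+(3,4).$$
Since $\eta=y/2$, we get
$$2c(3,3,1)+c(3,1,3)=2c(6,1)+2c(3,4).\tag{7}$$

Because $\xi=x+\eta$, each $c$ is a sum of coefficients of $\Psi$ in the letters $\xi,\eta$. The sum runs over the words obtained by replacing every $x$, and any subset of the $\eta$'s, by $\xi$. The coefficient of $\xi^{6-j}\eta\xi^j$ in $e_6$ is $(-1)^j\binom6j$. The coefficient of $\xi^i\eta\xi^j\eta\xi^k$ in $\omega$, for $i+j+k=5$, is $(-1)^{j+1}\binom6j$. Listing the contributions by increasing depth,
$$\begin{aligned}
c(6,1)&=(1-6)-1=-6,\\
c(3,4)&=(1+15)+20=36,\\
c(3,3,1)&=(1-6+15)+(-1+20-15)-6q=14-6q,\\
c(3,1,3)&=(1-20+15)+(-15+20-1)+(-12-4q)=-12-4q.
\end{aligned}$$
So (7) reads $16-16q=60$, and $q=-11/4$. Both $6$ and $-11/4$ are $-1$ modulo $7$. Hence $\Psi^{(3)}\equiv-P_1-P_2=-S_3$. ∎

### 6.3. The quotient

The following construction is motivated by geometry. Pass to the cyclic cover $\mathbb G_m\setminus\mu_\ell$, fill in $0$ and $\infty$, and divide by inversion. We only need its algebraic form.

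Let $J$ be the ideal of $A$ generated by $x^\ell$ and all $\tau$-odd elements of $A$. Note that $x^\ell=\xi^\ell+\sum_{i\ge1}(-1)^iS_i$ lies in $A$, and that $z^\ell=\tau(x^\ell)$ lies in $J$.

Killing the odd elements amounts to killing the free generators $\xi^\ell,e_1,e_3,\dots,e_{\ell-2}$. The relation $x^\ell=0$ then reads $e_{\ell-1}+S_3+S_5+\dots+S_\ell=0$, and it eliminates $e_{\ell-1}$. Thus $E=A/J$ is free:
$$E=\mathbb F_5\langle e,a\rangle\quad(\ell=5),\qquad E=\mathbb F_7\langle e,a,b\rangle\quad(\ell=7),$$
where $e,a,b$ are the images of $e_0,e_2,e_4$.

Grade $E$ by word length. In $E$, let $O(d)$ denote terms of length $\ge d$. The projection $\pi:A\to E$ maps terms of depth $\ge d$ to terms of length $\ge d$, and
$$\pi(e_i)=0\quad(i\text{ odd or }i\ge\ell),\qquad\pi(e_{\ell-1})=-\pi(S_3)+O(5).\tag{8}$$

The derivation $\Delta$ preserves $A$ by Lemma 5.1. It commutes with $\tau$, and $\Delta(x^\ell)=[\psi,x^\ell]$. So it preserves $J$. Hence $\delta_n$ induces on $E$ the derivation
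$$\bar\delta_n=\Delta-\operatorname{ad}\pi(\psi_n).$$
It suffices to prove that the $\bar\delta_n$ are Lie free.

We have $\partial x^\ell=[\eta,x^\ell]$ and $\partial z^\ell=-[\eta,z^\ell]$. So every $\partial^j(x^\ell-z^\ell)$ lies in $J$. Put $u=\pi(\partial\beta)$ and $v=\pi(\partial^3\beta)$. Formulas (2) and (5) give, in $E$,
$$\Delta e=O(\ell),\qquad\Delta a=[u,e]+O(\ell),\qquad\Delta b=6[u,a]+[v,e]+O(\ell).\tag{9}$$
The last formula is needed only for $\ell=7$.

By Lemma 6.1, $\pi(S_3)=[e,[e,a]]$ for $\ell=5$. For $\ell=7$, $\pi(S_3)$ equals
$$w=[e,[e,b]]+3[a,[a,e]].$$
Lemma 6.1 and formulas (3), (5), (8) give the following table.

| $\ell$ | $n$ | $\pi(\psi_n)$ | $\beta$ | $u,\ v$ |
|---|---|---|---|---|
| 5 | 3 | $a+O(2)$ | $-e_3+O(3)$ | $O(3)$ |
| 5 | 4 | $-[e,a]+O(3)$ | $\langle12\rangle+O(4)$ | $O(4)$ |
| 5 | 5 | $2[e,[e,a]]+O(4)$ | $-e_5-2[\eta,\omega]+O(5)$ | $O(5)$ |
| 7 | 3 | $a+O(2)$ | $-e_3+O(3)$ | $u=-b+O(3),\ v=O(3)$ |
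| 7 | 5 | $b+O(2)$ | $-e_5+O(3)$ | $O(3)$ |
| 7 | 6 | $-[e,b]+O(3)$ | $4\langle14\rangle+3\langle23\rangle+O(4)$ | $O(4)$ |
| 7 | 7 | $-2w+O(4)$ | $-e_7+2[\eta,\omega]+O(5)$ | $O(5)$ |

The last column is checked as follows.

- For odd $n<\ell$ it is immediate from (8).
- For $n=\ell-1$, the depth-two part of $\partial\beta$ is $\langle13\rangle$ if $\ell=5$, and $4\langle15\rangle+7\langle24\rangle=4\langle15\rangle$ if $\ell=7$. Every term of this element, and of its image under $\partial^2$, has an odd index or an index $\ge\ell-1$. So its projection is $O(4)$.
- For $n=\ell$ we have $\pi(\omega)=0$. For $j\ge1$, every term of $\partial^j\omega=\partial^{j-1}[e_0,e_{\ell-1}]$ has an index $\ge\ell-1$. Hence $\pi(\partial^j[\eta,\omega])=O(5)$ for all $j\ge0$.

### 6.4. End of the proof

Grade the derivations of $E$ by how much they raise word length. By (F1), it suffices to show that the lowest components of the $\bar\delta_n$ are Lie free. They can be read from (9) and the table.

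**The prime 5.** The lowest components of $\bar\delta_3,\bar\delta_4,\bar\delta_5$ are
$$-\operatorname{ad}a,\qquad\operatorname{ad}[e,a],\qquad-2\operatorname{ad}[e,[e,a]].$$
For the order $e>a$, the leading words of the three elements are $a$, $ea$ and $eea$. So (F2) applies.

**The prime 7.** The lowest components of $\bar\delta_5,\bar\delta_6,\bar\delta_7$ are $-\operatorname{ad}b$, $\operatorname{ad}[e,b]$ and $2\operatorname{ad}w$. The lowest component of $\bar\delta_3$ is the derivation
$$\theta:\quad e\mapsto-[a,e],\qquad a\mapsto[e,b],\qquad b\mapsto5[a,b].$$
We claim that the family
$$\theta^jb,\qquad\theta^jw,\qquad\theta^j[e,b]\qquad(j\ge0)\tag{10}$$
is free in $E$.

Grade $E$ now by the degree in $e$. The lowest component $\theta_0$ of $\theta$ kills $a$ and agrees with $\theta$ on $e$ and $b$. Put $\varepsilon_j=(\operatorname{ad}a)^je$ and $b_j=(\operatorname{ad}a)^jb$. These elements form a free family by (F2), and
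$$\theta_0\varepsilon_j=-\varepsilon_{j+1},\qquad\theta_0b_j=5b_{j+1}.$$
The lowest components of the elements (10) are therefore
$$5^jb_j,\qquad3(-1)^j\varepsilon_{j+2},\qquad\sum_{i=0}^j\binom ji(-1)^i5^{j-i}[\varepsilon_i,b_{j-i}].$$
Order the letters $\varepsilon_j,b_j$ so that $\varepsilon_0$ is the largest. The leading words are then $b_j$, $\varepsilon_{j+2}$ and $\varepsilon_0b_j$. None is a prefix of another, so the claim follows from (F2) and (F1).

Consider the map from the free Lie algebra on four generators to $\operatorname{Der}(E)$ given by $\theta,\operatorname{ad}b,\operatorname{ad}[e,b],\operatorname{ad}w$. We have $[\theta,\operatorname{ad}p]=\operatorname{ad}(\theta p)$ for $p\in E$. By the claim and (F3), the map is injective on the ideal generated by the last three generators. This ideal contains all commutators, so the kernel is central, and hence zero.

This proves Theorem D, and with it Theorems A and B and Corollary C. ∎

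**Remark.** Sections 3 and 4 apply to every regular prime. They reduce the surjectivity of $\rho_\ell$ to the freeness of $(\ell+1)/2$ derivations over $\mathbb F_\ell$. The argument of §6 stops at $\ell=11$. From that prime on, the lowest components of $\bar\delta_3,\bar\delta_5,\bar\delta_7,\bar\delta_9$ satisfy Ihara's depth-two relation in weight $12$, recalled in [Fu1, §2.3]. Terms of higher depth would then be needed.
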